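\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }

\title{\bf Observability of wave equations with arbitrary time-dependent
potentials: necessity of the convexity condition and the optimal time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
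\maketitle

\begin{abstract}
We characterize the sets that observe the Dirichlet wave equation for all
bounded time-dependent potentials, on any smooth bounded domain in dimension
$n\ge2$. Up to the distinction between a set and its closure, the classical
Carleman hypothesis is necessary as well as sufficient: the unobserved region
must carry a strictly convex function with negative outer normal derivative
on the boundary of the domain. If there is no such function, a single smooth
real potential admits a nonzero wave that is invisible for all positive times.

On convex domains we also determine the optimal observation time. When the
unobserved region is an interior convex body, this time is twice its
circumradius, whereas the geometric control time is its diameter. Finally,
every smooth domain has observation sets of almost full measure that satisfy
the geometric control condition in an arbitrarily short time and admit a
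time-periodic invisible wave.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be bounded and connected, with smooth
boundary. For $T>0$ and a real potential $V\in L^\infty((0,T)\times\Omega)$,
consider
\begin{equation}\label{eq:wave}
\begin{cases}
p_{tt}-\Delta p+V(t,x)p=0&\text{in }(0,T)\times\Omega,\\
p=0&\text{on }(0,T)\times\partial\Omega,\\
(p,p_t)(0)=(p_0,p_1)\in X_\Omega\triangleq L^2(\Omega)\times H^{-1}(\Omega).
\end{cases}
\end{equation}
An open set $\omega\subset\Omega$ observes \eqref{eq:wave} in time $T$ if all
solutions satisfy
\begin{equation}\label{eq:obs}
\|(p_0,p_1)\|_{X_\Omega}^2\le C\int_0^T\!\int_\omega|p|^2\,\mathrm dx\,\mathrm dt.
\end{equation}
This inequality is dual to exact controllability from $\omega$ \cite{Lions}.

For $V=0$ the relevant hypothesis is the geometric control condition (GCC),
which asks that all generalized rays reach the observation set within a fixed
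time \cite{BLR,BG,BDL}. It remains sufficient for potentials independent of
time \cite{LL}. For general $V(t,x)$, the known results use Carleman estimates
and require a convex or pseudoconvex weight with a sign condition on the
unobserved boundary \cite{Tataru,LTY,Zhang,FYZ,DZZ,Shao}. Such hypotheses are
more restrictive than GCC \cite{Miller}.

On the negative side, Kumano-go \cite{Kumanogo}, Alinhac--Baouendi \cite{AB}
and Guisset--Shao \cite{GS} showed that unique continuation can fail across
timelike surfaces that are not strongly pseudoconvex. The closest earlier work
is that of Liao--L\"u--Zhang \cite{LLZ}. In each dimension they construct a
particular domain, an observation set satisfying GCC, and a smooth real
periodic potential with an invisible wave. They also prove observability on
the disk from a neighborhood of a central disk and a cross-cut. They leave
open the characterization of the sets that observe all bounded potentials,
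and the optimal time on the disk.

\medskip
This paper addresses both questions. Theorem~\ref{thm:main} shows that the
convexity hypothesis is necessary on every smooth domain.
Theorem~\ref{thm:gcc} gives a periodic counterexample under GCC on every
prescribed domain. Theorem~\ref{thm:time} shows that, on a convex domain, the
shortest time allowed by a pseudoconvex weight is optimal. The sufficiency
statements are classical in substance, and the new results are their converses.

The proof has an analytic part and a geometric part. Call an open spacetime
set a \emph{trap} if every point of its closure lies on a light ray, possibly
reflected, whose two ends belong to the set. We show that each trap produces
a wave supported near it and its rays. As in \cite{AB,LLZ}, we add
geometric-optics waves of increasing frequency. However, we never divide by an
oscillating function. Instead we perturb the potential at the same frequency
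as the wave and cancel the residual with the mean of their product, in the
manner of Nash \cite{Nash}. Thus no analysis of nodal sets or of junctions is
needed.

The geometric part produces a trap when no weight exists. The absence of a
weight gives a closed set with a local maximum property, analogous to that of
polynomial hulls \cite{Rossi} and rank-one convex hulls \cite{Kirchheim,MS}.
We thicken this set by an amount that depends on time. The theorem on sums of
Crandall--Ishii--Lions \cite{CIL} then shows that the thickened set lies in a
trap. The boundary factor in the thickening is modeled on \cite{LS}.

Two matters are not settled here. Our lower bound on the observation time
requires the domain to be convex near the unobserved part of its boundary,
and we do not estimate how $C$ depends on $\|V\|_\infty$.

Section~\ref{sec:results} contains the statements. Section~\ref{sec:positive}
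proves observability from a weight, Section~\ref{sec:waves} constructs a wave
from a trap, and Section~\ref{sec:geometry} constructs traps. These three
sections are combined in Section~\ref{sec:proofs}.

\section{Main results}\label{sec:results}

Write $\Box\triangleq\partial_t^2-\Delta$, $M\triangleq\R\times\Ob$ and
$\partial M\triangleq\R\times\partial\Omega$. Subsets of $M$ carry the relative
topology. Let $\nu$ be the outer normal of $\Omega$. Fix
$\rho\in C_c^\infty(\R^n)$ equal near $\partial\Omega$ to the signed distance,
positive inside. A vector $(v_0,v_x)\ne0$ is \emph{null} if $|v_0|=|v_x|$ and
\emph{spacelike} if $|v_0|<|v_x|$. A dot denotes the Euclidean product.

We call $\omega$ \emph{uniformly observing in time $T$} if \eqref{eq:obs}
holds for every bounded $V$, with $C$ uniform on bounded subsets of $L^\infty$.
An \emph{invisible wave for $\omega$ over an interval $J$} is a real pair
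$p,V\in C^\infty(J\times\Ob)$ with
\[
\Box p+Vp=0,\qquad p|_{J\times\partial\Omega}=0,\qquad
p|_{J\times\omega}=0,\qquad p\not\equiv0.
\]
Its state $(p,p_t)$ is nonzero at every time, by uniqueness for the Cauchy
problem. Hence, for this $V$, observability and exact controllability fail on
every bounded subinterval of $J$.

A compact set $K\subset\Ob$ satisfies the \emph{convexity condition} if there
is $d\in C^\infty(\R^n)$ with
\begin{equation}\label{eq:CC}\tag{CC}
\nabla^2d>0\ \text{ on }K,\qquad
\partial_\nu d<0\ \text{ on }K\cap\partial\Omega.
\end{equation}
We also need its spacetime version. A smooth function $\varphi$ is
\emph{admissible} at $z\in M$ if $\nabla^2\varphi(z)(v,v)>0$ for all null $v$
and, when $z\in\partial M$, also $\partial_\nu\varphi(z)<0$. A \emph{weight for
$(K,T)$} is a function admissible on $[0,T]\times K$, negative on
$\{0,T\}\times K$ and positive on $\{T/2\}\times K$. Set
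\[
T_*(K)\triangleq\inf\{T>0:(K,T)\text{ has a weight}\}\in[0,\infty].
\]

\begin{theorem}[The convexity alternative]\label{thm:main}
Let $K\subset\Ob$ be compact and let $\omega\subset\Omega$ be open.
\begin{enumerate}
\item[(i)] If $K$ satisfies \eqref{eq:CC}, then $T_*(K)<\infty$. If moreover
$\omega\supset\Omega\setminus K$, then $\omega$ is uniformly observing in every
time $T>T_*(K)$.
\item[(ii)] If $K$ does not satisfy \eqref{eq:CC} and
$\overline\omega\cap K=\varnothing$, then $\omega$ has an invisible wave over
$[0,\infty)$.
\end{enumerate}
\end{theorem}

An \emph{enlargement} of $\omega$ is the intersection of $\Omega$ with an open
neighborhood of $\overline\omega$.

\begin{corollary}[Characterization]\label{cor:char}
For an open set $\omega\subset\Omega$ the following are equivalent.
\begin{enumerate}
\item[(a)] Every compact subset of $\Ob\setminus\overline\omega$ satisfies
\eqref{eq:CC}.
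\item[(b)] Every enlargement of $\omega$ is uniformly observing in some finite
time.
\item[(c)] No enlargement of $\omega$ has an invisible wave over $[0,\infty)$.
\end{enumerate}
\end{corollary}

\begin{remark}[Scope]
For a family $\omega_s=\{x\in\Omega:b(x)>s\}$ with $b\in C(\Ob)$,
Theorem~\ref{thm:main} decides every value of $s$ with at most one exception.
The potential in (ii) is bounded on bounded time intervals, but we do not claim
a bound as $t\to\infty$.
\end{remark}

\begin{remark}[A tripod]
In the unit disk, let $K$ consist of three radii at angles $2\pi/3$. A function
satisfying \eqref{eq:CC} would have negative derivative at the center along
each radius. This is impossible, since the three directions sum to zero. Thus
the complement of a thin neighborhood of $K$ has an invisible wave, although it
satisfies GCC.
\end{remark}

In the next statement GCC refers, as usual, to the relatively open set
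$\Ob\setminus K$. It implies observability of the free wave \cite{BLR,BDL}.

\begin{theorem}[Periodic counterexamples on every domain]\label{thm:gcc}
\leavevmode
\begin{enumerate}
\item[(i)] For every $\eps>0$ there is a compact $K\subset\Ob$ with $|K|<\eps$
such that $\omega=\Omega\setminus K$ satisfies GCC in time $\eps$ and has a
$2\pi$-periodic invisible wave over $\R$.
\item[(ii)] Every $\omega\Subset\Omega$ that is a finite union of convex open
sets with disjoint closures has a $2\pi$-periodic invisible wave over $\R$.
\end{enumerate}
\end{theorem}

Part (ii) includes the observation sets of \cite[Theorems~2.1 and~2.5]{LLZ}.

We say that $\Omega$ is \emph{convex near $K$} if, for some $r_1>0$, we have
$(x-y)\cdot\nu(y)\le0$ whenever $y\in\partial\Omega$, $x\in\Ob$,
$\dist(y,K)<r_1$ and $|x-y|<r_1$. This holds if $\Omega$ is convex, or if
$K\subset\Omega$.

\begin{theorem}[The optimal time]\label{thm:time}
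Suppose that $\Omega$ is convex near the compact set $K$, and that
$\overline\omega\cap K=\varnothing$. For every $0<T<T_*(K)$, the set $\omega$
has an invisible wave over $[0,T]$.
\end{theorem}

\begin{corollary}[Circumradius and diameter]\label{cor:radius}
Let $K\subset\Omega$ be a compact convex set with nonempty interior, and let
$R(K)$ be its circumradius. Then $\omega=\Omega\setminus K$ is uniformly
observing in every time $T>2R(K)$, and has an invisible wave over $[0,T]$ for
every $T<2R(K)$.
\end{corollary}

Here GCC holds for $T>\operatorname{diam}K$. For a regular simplex the two
thresholds differ by the factor $\sqrt{2n/(n+1)}$.

\section{Observability from a weight}\label{sec:positive}

The arguments of this section are standard; compare \cite[Chapter~28]{H} and
\cite{Tataru,BLR}. We include them because our weights are constrained only on
$K$ and may have critical points.

\begin{proposition}\label{prop:positive}
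If $(K,T)$ has a weight and $\omega\supset\Omega\setminus K$, then $\omega$ is
uniformly observing in time $T$.
\end{proposition}

Fix such a weight $\varphi$ and put $Q\triangleq(0,T)\times\Omega$. Let
$g=\langle\cdot,\cdot\rangle$ be the Minkowski form $|v_x|^2-v_0^2$. Set
$Du\triangleq(-u_t,\nabla_xu)$ and $P\triangleq-\Box$. Throughout the paper,
$\Theta$ is a smooth convex function with $\Theta=0$ on $(-\infty,0]$ and
$\Theta'>0$ on $(0,\infty)$.

By Finsler's lemma, a quadratic form that is positive on null vectors becomes
positive definite after subtracting a multiple of $g$. A partition of unity
therefore gives, on any compact set where $\varphi$ is admissible, a smooth
function $m$ with
\begin{equation}\label{eq:finsler}
\nabla^2\varphi-mg>0.
\end{equation}
Let $\ell,b$ be smooth, let $a\triangleq P\ell+b$, and let $u\in H^2(Q)$ be real
and vanish on $\partial M$. Suppose that, near $t=0$ and $t=T$, either $u=0$ or
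$\ell=b=0$ near $\supp u$. Integration by parts gives
\begin{equation}\label{eq:identity}
-\int_QPu\,\bigl(2\langle D\ell,Du\rangle+au\bigr)
=\int_Q\Bigl[2\nabla^2\ell(Du,Du)+b\langle Du,Du\rangle-\tfrac12(Pa)u^2\Bigr]
-\int_0^T\!\!\int_{\partial\Omega}\partial_\nu\ell\,|\partial_\nu u|^2.
\end{equation}

\begin{lemma}[Unique continuation]\label{lem:uc}
A finite-energy solution of \eqref{eq:wave} that vanishes on
$(0,T)\times\omega$ is zero.
\end{lemma}

\begin{proof}
Otherwise $F\triangleq\supp p\subset[0,T]\times K$ meets $\{t=T/2\}$. Hence
$\varphi|_F$ attains its maximum at a point $z_0$ with $0<t_0<T$.

We may assume that $\mathrm d\varphi(z_0)\ne0$, retaining only a local maximum
and admissibility at $z_0$. Indeed, a critical point $z_0$ is not on
$\partial M$. For small $\delta>0$ the form $H=\nabla^2\varphi(z_0)-\delta I$
is positive on null vectors, and $H(w,w)<0$ for small $w\ne0$ with $z_0+w\in F$.
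Fix a small ball about $z_0$ and then a sufficiently short null vector $v$. The
admissible function $H(z-z_0+v,z-z_0+v)$ is positive at $z_0$ and negative where
$F$ meets the boundary sphere. It therefore has a positive local maximum on
$F$. That point is not critical, since the only critical value is zero.

Subtract a small multiple of $|z-z_0|^2$ to make the maximum strict. Take $m$
from \eqref{eq:finsler}, and put $\phi=e^{N\varphi}$, $\widetilde m=N\phi m$ and
$s=\langle D\varphi,D\varphi\rangle$. For large $N$ we have, near $z_0$,
$\nabla^2\phi-\widetilde mg>0$ and
\[
(\nabla^2\phi+\widetilde mg)(D\phi,D\phi)
=N^3\phi^3\bigl[(\nabla^2\varphi-mg)(D\varphi,D\varphi)+2ms+Ns^2\bigr]>0.
\]
Let $f\in H^2$ be supported near $z_0$ and vanish on $\partial M$. Put
$\ell=\tau\phi$, $b=-2\tau\widetilde m$ and $u=e^\ell f$. Then
$e^\ell Pf=S-A$, where
\[
S=Pu+(\langle D\ell,D\ell\rangle+b)u,\qquad A=2\langle D\ell,Du\rangle+au.
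\]
The integral $-\int SA$ is the right side of \eqref{eq:identity} plus
\[
\int\bigl[2\tau^3(\nabla^2\phi+\widetilde mg)(D\phi,D\phi)+O(\tau^2)\bigr]u^2.
\]
The boundary contribution is nonnegative. For large $\tau$ we obtain
$\tau^3\|e^{\tau\phi}f\|_2^2\le C\|e^{\tau\phi}Pf\|_2^2$. Mollification in time
and elliptic regularity extend this to $f\in H^1$ with $Pf\in L^2$.

Take $f=\chi p$, where $\chi$ is a cutoff equal to one near $z_0$. Absorb the
potential and let $\tau\to\infty$. Since $\phi<\phi(z_0)$ on
$F\cap\supp\mathrm d\chi$, the solution vanishes near $z_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
We first estimate free waves and then treat the potential by compactness.

\step{Step 1. The free equation.}
Choose $\tau\in(0,T/4)$ and a compact neighborhood $K_1$ of $K$ in $\Ob$ such
that, over $K_1$, the weight is admissible, negative within time $\tau$ of
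$\{0,T\}$, and positive within time $\tau$ of $T/2$. Let $\kappa(x)$ be a
cutoff supported in $K_1$ and equal to one near $K$. Let $K_2$ be the closure
of $\{\kappa\ne1\}$ in $\Ob$.

For a free Dirichlet wave $y$, use \eqref{eq:identity} with $u=\kappa y$,
$\ell=\Theta(\varphi)$ and $b=-2\Theta'(\varphi)m$. The gradient terms on the
right are at least $c\,\Theta'(\varphi)|Du|^2$, and $Pu$ is supported over
$K_2$. Conservation of the energy $E(y)$ gives
\[
E(y)\le C\int_\tau^{T-\tau}\!\!\int_{K_2}|Dy|^2+C\|y\|_{L^2(Q)}^2.
\]
Let $I=(\tau/2,T-\tau/2)$. Multiply $\Box y=0$ by $\kappa_1^2y$, where
$\kappa_1\in C_c^\infty(I\times(\Ob\setminus K))$ equals one on
$[\tau,T-\tau]\times K_2$. This bounds the spatial gradient there by $y_t$ and
$y$.

A free wave $f$ with data $(p_0,p_1)\in X_\Omega$ is the time derivative of the
finite-energy wave $y$ with data $(\Delta^{-1}p_1,p_0)$. By density,
\begin{equation}\label{eq:free}
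\|(p_0,p_1)\|_{X_\Omega}^2\le C\|f\|_{L^2(I\times\omega)}^2+C\|y\|_{L^2(Q)}^2.
\end{equation}

\step{Step 2. Compactness and uniqueness.}
Suppose that $V_j$ is bounded in $L^\infty$, that the solutions $p_j$ have data
of norm one, and that $p_j\to0$ in $L^2((0,T)\times\omega)$. Write
$p_j=f_j+q_j$, where $f_j=\partial_ty_j$ is free and $q_j$ has zero data. Both
$q_j$ and $y_j$ are bounded in $H^1(Q)$. Along a subsequence they converge in
$L^2(Q)$, and $V_j\to V$ weakly$^*$. By \eqref{eq:free}, the data form a Cauchy
sequence in $X_\Omega$. Hence $p_j$ converges in $L^2(Q)$ to a nonzero solution
$p=f+q$ with potential $V$, which vanishes on $(0,T)\times\omega$.

On that cylinder $f=-q$ belongs to $H^1$. Applying \eqref{eq:free} to the time
difference quotients of $f$ shows that the data belong to $H_0^1\times L^2$.
This contradicts Lemma~\ref{lem:uc}.
\end{proof}

\section{Construction of a wave from a trap}\label{sec:waves}

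In this section the time axis $\TT$ is $\R$ or $\R/2\pi\Z$, and
$M=\TT\times\Ob$.

\subsection{Links, tubes and traps}

A \emph{link} is a curve $(t,x(t))$, $a\le t\le b$, with $0<b-a\le1$ and
$x(a),x(b)\in\Omega$, of one of two kinds. Either $x(t)$ is a unit-speed segment
in $\Omega$, or it is a unit-speed billiard path that meets $\partial\Omega$
exactly once, transversally. Its \emph{inner points} are those with $a<t<b$.

For small $\sigma\in\R^n$, let $x(t,\sigma)$ be the ray that starts from
$x(a)+\sigma$ with the same direction $\theta$. For a reflected link we also
require $\partial_\sigma x(t,0)$ to be invertible along the outgoing leg. At the
start of that leg this matrix is an orthogonal reflection. The requirement
therefore holds for short legs, uniformly away from tangential incidence.

Let $r_0$ be small and $0<r\le r_0$. The rays with $|\sigma|\le r$ are links.
Their incoming and outgoing legs fill compact sets $\cT_-(r)$ and $\cT_+(r)$,
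on which $\sigma$ defines smooth functions $\sigma_-$ and $\sigma_+$. For a
straight link, $\cT_+$ is empty and all terms with index $+$ are omitted. The
\emph{tube} $\cT(r)\triangleq\cT_-(r)\cup\cT_+(r)$ is a neighborhood in $M$ of
every inner point.

Let $\theta_\pm$ be the ray directions and set
$\psi_\pm\triangleq-\theta\cdot\sigma_\pm$. The method of characteristics gives
$\mathrm d\psi_\pm=(1,-\theta_\pm)$. We have $\psi_+=\psi_-$ on $\partial M$
and, for small $r_0$,
\begin{equation}\label{eq:nonres}
1-\theta_+\cdot\theta_-\ge c>0\qquad\text{on }\cT_+(r_0)\cap\cT_-(r_0).
\end{equation}

Let $J\subset\TT$ be closed, and let $O\subset U\subset M$ be open. We call $O$
a \emph{trap in $U$ over $J$} if every point of $\overline O$ with $t\in J$ is
an inner point of a link in $U$ whose two ends lie in $O$.

\begin{theorem}[Waves carried by a trap]\label{thm:trap}
Let $O$ be a trap in $U$ over $J$, and let $z_0\in O\setminus\partial M$. There
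are real $p,V\in C^\infty(M)$ with
\[
\Box p+Vp=0\ \text{ on }J\times\Ob,\qquad p|_{\partial M}=0,\qquad
\supp p\subset U,\qquad p(z_0)>0.
\]
\end{theorem}

\subsection{Reducing the residual in one tube}

Fix a link, its radius $r_0$, and cutoffs $\chi_0,\chi\in C_c^\infty((a,b);[0,1])$
in time, with $\chi=1$ near $\supp\chi_0$. The \emph{end region} $Z$ is the
closure of $\cT(r_0)\cap\{\chi_0\ne1\}$. Let $\|\cdot\|_k$ be the $C^k$ norm on
a compact time slab that is a neighborhood of $[a,b]\times\Ob$.

\begin{lemma}[One correction]\label{lem:step}
There is $c>0$ such that, for every $A\ge1$ and every integer $L\ge1$, there are
constants $\mu_*,C_0,C_1,\dots$ with the following property. Let $\mu\ge\mu_*$,
$0<\eps\le1$ and $r_0/2\le r\le3r_0/4-c/\mu$. Let $u,V,f$ be real and smooth,
put $N_k\triangleq1+\|u\|_k+\|V\|_k+\|f\|_k$, and assume
\[
\supp f\subset\cT(r)\cap\supp\chi_0,\qquad|f|\le A\eps^2,\qquad
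N_k\le\mu^{(k+1)/2}\quad(0\le k\le2L+3).
\]
Then there are real smooth $w,h,f'$ supported in $\cT(r+c/\mu)$, with
$w|_{\partial M}=0$ and $\supp f'\subset\supp\chi_0$, such that
\begin{gather}
f+(\Box+V)w+h(u+w)=f'\quad\text{outside }Z,\label{eq:step}\\
|f'|\le\mu^{-L},\qquad|w|\le2\eps,\label{eq:small}\\
\|w\|_k+\|h\|_k\le C_k\eps\mu^{3k},\qquad
\|f'\|_k\le C_k\mu^{3k+6}N_k\qquad(k\ge0).\label{eq:growth}
\end{gather}
\end{lemma}

\begin{proof}
Put $\lambda=\mu^3$. In this proof $F=O(B)$ means
$|\partial^\alpha F|\le C_\alpha B\mu^{|\alpha|}$ on $[a,b]\times\Ob$ for every
$\alpha$. The constants depend only on $A$, $L$ and the fixed geometry.

\step{Step 1. Smooth the data.}
Convolve at scale $1/\mu$ with kernels of integral one whose moments of orders
$1,\dots,2L+2$ vanish. Near $\partial M$, use a partition of unity and kernels
supported in inward cones. This gives $\bar u,\bar V=O(\mu)$ and
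$\bar f=O(\eps^2)$, with
\begin{equation}\label{eq:moll}
|u-\bar u|+|V-\bar V|+|f-\bar f|\le C\mu^{-2L-3}N_{2L+3}\le C\mu^{-L-1}.
\end{equation}
Moreover $\supp\bar f\subset S\triangleq\cT(r')$, where $r'=r+c'/\mu$ and $c'$
is a geometric constant. Set $r''=r'+1/\mu$ and $c=c'+1$.

A \emph{profile} is a finite sum
\[
\sum_{m\in\Z^2}F_m\,e^{\mathrm i\lambda(m_-\psi_-+m_+\psi_+)}.
\]
We require $F_m$ to be supported in $\cT(r'')$, and in $\cT_\pm(r'')$ whenever
$m_\pm\ne0$. Profiles are multiplied and differentiated term by term. All
bounds and support statements for a profile refer to its coefficients. We call
$F_0$ its \emph{mean}, and $m_-+m_+$ the \emph{degree} of the mode $m$. The
number of modes used below is bounded in terms of $L$.

\step{Step 2. Invert the wave operator on profiles with zero mean.}
Let $F=O(B)$ be a real profile with zero mean. We claim that there is a real
profile $y$, vanishing on $\partial M$, with
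\begin{equation}\label{eq:solver}
y=O(B\mu^{-3}),\qquad(\Box+\bar V)y+F=O(B\mu^{-1}).
\end{equation}
If $F$ has only nonzero degrees, so does $y$. If $F$ has only degree zero and is
supported in $S$, the same holds for $y$.

For a mode with $m_-m_+\ne0$, put
\[
y_m=\frac{F_m}{2\lambda^2m_-m_+(1-\theta_+\cdot\theta_-)}.
\]
By \eqref{eq:nonres} this is $O(B\lambda^{-2})$, and its remainder is
$O(B\mu/\lambda)$. For the remaining modes use
\[
\Box(Ye^{\mathrm ij\lambda\psi_\pm})
=e^{\mathrm ij\lambda\psi_\pm}(\mathrm ij\lambda\,\mathcal L_\pm Y+\Box Y),
\qquad
\mathcal L_\pm\triangleq2(\partial_t+\theta_\pm\cdot\nabla)+\Box\psi_\pm.
\]
For $j\ne0$, first solve $\mathrm ij\lambda\mathcal L_-y_{(j,0)}=-F_{(j,0)}$
along the incoming rays, with zero data at $t=a$. All modes of degree $j$ have
the same phase on $\partial M$. Solve
$\mathrm ij\lambda\mathcal L_+y_{(0,j)}=-F_{(0,j)}$ along the outgoing rays,
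with the boundary data that make the coefficients of degree $j$ sum to zero.
These solutions are $O(B/\lambda)$, with remainders $O(B\mu^2/\lambda)$.

The modes of degree zero leave a nonoscillatory boundary value
$\beta(\sigma)=O(B\lambda^{-2})$. Cancel it by taking $y_0=-\beta(\sigma_-)$ on
$\cT_-(r_0)$, extended by zero. Its remainder is $O(B\mu^2\lambda^{-2})$.
Taking real parts proves the claim.

\step{Step 3. Cancel the mean with the potential.}
Choose real nowhere vanishing solutions of $\mathcal L_\pm\alpha_\pm=0$ on
$\cT_\pm(r_0)$, with $|\alpha_\pm|\le1/2$ and $\alpha_+=-\alpha_-$ on
$\partial M$. Let $\kappa(\sigma)$ be a cutoff with values in $[0,1]$, equal to
one for $|\sigma|\le r'$, zero for $|\sigma|\ge r''$, and with
$\kappa(\sigma_\pm)=O(1)$. Set
\[
a_\pm=\kappa(\sigma_\pm)\alpha_\pm,\qquad
w_0=\eps\bigl(a_-\cos\lambda\psi_-+a_+\cos\lambda\psi_+\bigr),\qquad h_0=0.
\]
Then $w_0|_{\partial M}=0$. The mean of $w_0^2$ is $\eps^2\mathfrak a$, where
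$\mathfrak a=(a_-^2+a_+^2)/2$ has a fixed positive lower bound on $S$.

We construct real profiles $w_k=w_0+O(\eps/\mu)$ vanishing on $\partial M$, and
$h_k=O(\eps)$ supported in $S$, such that
\begin{equation}\label{eq:induction}
R_k\triangleq\bar f+(\Box+\bar V)w_k+h_k(\bar u+w_k)=R_k'+R_k'',\qquad
R_k'=O(\eps^2\mu^{-k}),\quad R_k''=O(\eps\mu^{2-k}).
\end{equation}
Here $R_k'$ is the part of degree zero, and it is required to be supported in
$S$. For $k=0$ this holds with $R_0'=\bar f$, since $\mathcal L_\pm a_\pm=0$.

Given $w_k,h_k$, let $e$ be the mean of $R_k$ and put
\[
h'=-\frac{e\,w_0}{\eps^2\mathfrak a}=O(\eps\mu^{-k}).
\]
This profile is supported in $S$ and has degrees $\pm1$. The profile
$F=R_k+h'w_0$ has zero mean, and its two parts satisfy the same conditions as
$R_k'$ and $R_k''$. Apply Step~2 to each part, and call the sum of the solutions
$y$. Then $y=O(\eps\mu^{-1-k})$. With $w_{k+1}=w_k+y$ and $h_{k+1}=h_k+h'$,
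\[
R_{k+1}=\bigl[F+(\Box+\bar V)y\bigr]+h'\bar u+h'(w_k-w_0)+h_{k+1}y.
\]
By \eqref{eq:solver}, both parts of the bracket gain a factor $\mu^{-1}$. The
term $h'\bar u$ is $O(\eps\mu^{1-k})$ and has degrees $\pm1$. The last two terms
are $O(\eps^2\mu^{-k-1})$ and are supported in $S$. This proves
\eqref{eq:induction} for $k+1$.

\step{Step 4. Cut off the ends.}
Set $w=\chi w_{L+3}$, $h=\chi h_{L+3}$ and
\[
E=f+(\Box+V)w+h(u+w),\qquad f'=\chi_0E.
\]
Since $E$ is supported in $\cT(r'')$, we have \eqref{eq:step}. On
$\supp\chi_0$,
\[
E=R_{L+3}+(f-\bar f)+(V-\bar V)w+h(u-\bar u).
\]
Thus \eqref{eq:moll} and \eqref{eq:induction} give $|f'|\le C\mu^{-L-1}$. Also
$|w|\le\eps(1+C/\mu)$. These bounds imply \eqref{eq:small} for large $\mu_*$.
Each derivative of a profile costs at most $C\lambda$, so Leibniz's rule gives
\eqref{eq:growth}.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem~\ref{thm:trap}]
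We apply Lemma~\ref{lem:step} repeatedly in a family of tubes. The errors in
their end regions are removed at the very end by division.

\step{Step 1. The initial pair.}
Each point of $\overline O$ with $t\in J$ lies on a link as in the definition
of a trap. Choose $r_0$ and $\chi_0$ so that $\cT(r_0)\subset U$, the end region
lies in $O\setminus\partial M$, and $\chi_0=1$ near the point. By compactness on
unit time slabs, we can select a locally finite family of these tubes, indexed
by $i=1,2,\dots$, such that the interiors of the sets
$\cT^i(r_0^i/2)\cap\{\chi_0^i=1\}$ cover $\overline O\cap(J\times\Ob)$.

Let $Z$ now denote the union of their end regions, which is closed. Take a
smooth $u$ supported in $O\setminus\partial M$ and equal to one on
$Z\cup\{z_0\}$, and take $V=0$. A partition of unity gives smooth $f_i$,
supported in $\cT^i(r_0^i/2)\cap\supp\chi_0^i$, with
\begin{equation}\label{eq:invariant}
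(\Box+V)u=\sum_if_i\qquad\text{on }(J\times\Ob)\setminus Z.
\end{equation}
A \emph{visit} to tube $i$ replaces $(u,V,f_i)$ by $(u+w,V+h,f_i')$, using
Lemma~\ref{lem:step}. By \eqref{eq:step} it preserves \eqref{eq:invariant}
without changing the other residuals.

\step{Step 2. The order of the visits.}
Visit number $j$ uses $\mu=\mu_j\triangleq\mu_0^{16^j}$. A \emph{round of level
$\ell$} visits the tubes with $i\le\ell$ in order, with
$L=L_\ell\triangleq2\ell\,16^\ell$. We start at level one, and each round is
followed by a round of the same or the next level.

At the first visit to tube $i$ take $\eps=2^{-i-3}$, and fix $A=A_i\ge1$ so that
the initial residual satisfies $|f_i|\le A_i\eps^2$. At a later visit, numbered
$j$, let $\ell'$ be the level of the preceding visit to this tube. That visit
occurred at most $\ell'$ steps earlier. Hence \eqref{eq:small} gives
$|f_i|\le\mu_j^{-2\ell'}$, and we take $\eps=\mu_j^{-\ell'}$.

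Let $N_k^\ell=1+\|u\|_k+\|V\|_k+\sum_{i\le\ell}\|f_i\|_k$, with norms on a
compact slab containing the slabs of the tubes $i\le\ell$. Call level $\ell$
\emph{ready} at step $j$ if the following hold for all $i\le\ell$ and
$k\le2L_\ell+3$:
\[
N_k^\ell\le\mu_j^{(k+1)/2},\qquad\mu_j\ge\max\{\mu_*,1+2C_k\},\qquad
\sum_{j'\ge j}\frac c{\mu_{j'}}\le\frac{r_0^i}4.
\]
Here $c,\mu_*,C_k$ are the constants for tube $i$, $A_i$ and $L_\ell$. The last
inequality controls the total growth of the radius. We perform only rounds whose
level is ready, so Lemma~\ref{lem:step} always applies. Choose $\mu_0$ so large
that level one is ready at step zero and $\sum_j2/\mu_j\le1/4$.

By \eqref{eq:growth}, a visit at level $\ell$ multiplies each of $N_k^\ell$ and
$N_k^{\ell+1}$ by at most $(1+2C_k)\mu_j^{3k+6}$, for every $k$. Since
$3k+7+(k+1)/2\le8(k+1)$, level $\ell$ remains ready. If we stayed at that level
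forever, the same bound would give
\[
\limsup_{j\to\infty}\frac{\log N_k^{\ell+1}}{\log\mu_j}
\le\frac{3k+7}{15}<\frac{k+1}2\qquad\text{for every }k.
\]
Thus level $\ell+1$ is ready after finitely many rounds, and we then pass to it.
In this way the level tends to infinity.

\step{Step 3. Pass to the limit.}
The first visits contribute a locally finite sum. Every other visit, of level
$\ell$ and number $j$, satisfies
\[
\|w\|_k+\|h\|_k\le\mu_j^{3k+2-\ell}\qquad(k\le2L_\ell+3).
\]
Hence $(u,V)$ converges locally in $C^\infty(M)$ to a real pair $(p,V_\infty)$,
and each $f_i$ tends uniformly to zero. The function $p$ vanishes on
$\partial M$ and is supported in $U$. By \eqref{eq:small}, the total change in
$u$ is at most $1/2$. Therefore $p\ge1/2$ on $Z\cup\{z_0\}$.

By \eqref{eq:invariant}, $E\triangleq(\Box+V_\infty)p$ vanishes on
$(J\times\Ob)\setminus Z$. Take a smooth $\kappa$ equal to one on $Z$ and
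supported in $\{p>1/4\}$. The potential $V=V_\infty-\kappa E/p$ is real and
smooth, and $\Box p+Vp=(1-\kappa)E=0$ on $J\times\Ob$.
\end{proof}

\section{Construction of traps}\label{sec:geometry}

We return to $M=\R\times\Ob$, and write its points as $z=(t,x)$ and
$\zeta=(s,y)$.

\subsection{The obstruction to a weight}

A closed set $F\subset M$ is a \emph{core} over an open interval $I$ if it has
the following property: whenever $\psi$ is smooth and $\psi|_F$ has a local
maximum at a point $\zeta$ with $s\in I$, the function $\psi$ is not admissible
at $\zeta$.

\begin{lemma}[Existence of cores]\label{lem:core}
\leavevmode
\begin{enumerate}
\item[(i)] If $K$ fails \eqref{eq:CC}, it contains a nonempty compact set $F_0$
such that $\R\times F_0$ is a core over $\R$.
\item[(ii)] If $(K,T)$ has no weight, then $[0,T]\times K$ contains a compact
core over $(0,T)$ that meets $\{t=T/2\}$.
\end{enumerate}
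\end{lemma}

\begin{proof}
(i) Condition \eqref{eq:CC} passes from a compact set to a neighborhood of it.
By Zorn's lemma, $K$ therefore contains a minimal compact set $F_0$ that fails
\eqref{eq:CC}. This set is nonempty.

Suppose that $\psi$ is admissible at $(s,y)$ and has a local maximum there on
$\R\times F_0$. Then $\psi_{tt}(s,y)\le0$. Adding the inequalities for the null
vectors $(\pm1,\theta)$ gives $\nabla_x^2\psi(s,y)>0$. Subtracting a small
quadratic and a constant from $\psi(s,\cdot)$ gives a function $d_1$ and a closed
ball $B$ about $y$ such that $d_1$ satisfies \eqref{eq:CC} on $B\cap\Ob$,
$d_1(y)>0$, and $d_1<0$ on $F_0\cap\partial B$.

Let $d_2=\Theta(d_1)$ in $B$ and $d_2=0$ outside. This function is smooth near
$F_0$ and satisfies the weak forms of \eqref{eq:CC} on $F_0$. The inequalities
are strict on $F_0\cap B\cap\{d_1>0\}$. The rest of $F_0$ is a proper compact
subset, so it satisfies \eqref{eq:CC} with some $d$. For large $N$, the function
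$d+Nd_2$ satisfies \eqref{eq:CC} on $F_0$, a contradiction.

\smallskip
(ii) Put $E=[0,T]\times K$ and $\Gamma=\{0,T\}\times K$. Let $\mathcal A$ be the
class of functions admissible on $E$. It contains $\rho+Nt^2$ for large $N$.
Define
\[
F\triangleq\{z\in E:\varphi(z)\le\max\nolimits_\Gamma\varphi
\text{ for all }\varphi\in\mathcal A\}.
\]
We use regularized maxima, obtained by convolving the function $\max$ with an
even nonnegative mollifier. A regularized maximum is convex, and its partial
derivatives are nonnegative with sum one. Hence it preserves admissibility. It
equals its largest argument when the others are sufficiently far below it.

If $E'\subset E\setminus F$ is compact, a finite covering and a regularized
maximum give $\varphi\in\mathcal A$ that is negative on $\Gamma$ and positive on
$E'$. Since there is no weight, $F$ must meet $\{t=T/2\}$.

Suppose that $\psi$ is admissible at $\zeta\in F$, with $0<s<T$, and has a local
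maximum there on $F$. As before, we can arrange that $\psi$ is admissible on
$B\cap M$, where $B$ is a closed ball about $\zeta$ disjoint from $\Gamma$, and
that
\[
\psi(\zeta)=2\delta>0,\qquad\psi<-2\delta\ \text{ on }F\cap\partial B.
\]
Choose $\varphi$ as above for $E'=E\cap\partial B\cap\{\psi\ge-2\delta\}$, and
choose $\varphi_0\in\mathcal A$ with $|\varphi_0|<\delta$ on $E$. For large $N$,
the function $\varphi_1=\varphi_0+N\Theta(\varphi)\in\mathcal A$ exceeds
$\psi+\delta$ on $E\cap\partial B$. Inside $B$, replace $\varphi_1$ by a
regularized maximum of $\varphi_1$ and $\psi$. The result belongs to
$\mathcal A$, is less than $\delta$ on $\Gamma$, and is at least $2\delta$ at
$\zeta$. This contradicts $\zeta\in F$.
\end{proof}

\subsection{Thickening a core}

We use the following form of the theorem on sums. For a locally compact set
$G\subset\R^{1+n}$ and $z\in G$, call $(\xi,X)$ a \emph{jet} of $G$ at $z$ if
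\[
\xi\cdot w+\tfrac12X(w,w)\ge-o(|w|^2)\qquad(w\to0,\ z+w\in G).
\]
A \emph{limiting jet} at $z$ is a limit of jets at points tending to $z$.
Suppose that $G,F$ are locally compact, that $\Phi$ is $C^2$ near $(z,\zeta)$,
and that $\Phi|_{G\times F}$ has a local minimum there. Put
$A=\nabla^2\Phi(z,\zeta)$. Then, for each $\delta>0$, there are limiting jets
$(\partial_z\Phi,X)$ of $G$ at $z$ and $(\partial_\zeta\Phi,Y)$ of $F$ at
$\zeta$ with
\begin{equation}\label{eq:sums}
\begin{pmatrix}X&0\\0&Y\end{pmatrix}\le A+\delta A^2.
\end{equation}
This is \cite[Theorem~3.2]{CIL}, applied to the zero functions on $G$ and $F$.

Let $F$ be a core over $I$. Let $J$ be a closed interval contained in an open
interval $J'$, and let $U\subset M$ be open. Consider a continuous function
$\Phi(z,\zeta)$ whose minimum over $\zeta\in F$ is attained and depends
continuously on $z$. Given $c\in\R$, set
\[
W\triangleq\{z\in J'\times\Ob:\min\nolimits_{\zeta\in F}\Phi(z,\zeta)<c\}.
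\]
A \emph{contact pair} is a point $(z,\zeta)\in(J\times\Ob)\times F$ with
$\Phi(z,\zeta)=c$. At such a pair we write $\xi\triangleq\partial_z\Phi$ and
$\eta\triangleq-\partial_\zeta\Phi$.

\begin{proposition}[Thickening criterion]\label{prop:thick}
Assume that $\overline W\subset U$. At every contact pair, assume that $s\in I$,
that $\Phi$ is smooth nearby, and that the following hold.
\begin{enumerate}
\item[(G1)] If $y\in\partial\Omega$, then $\eta_x\cdot\nu(y)<0$. If
$x\in\partial\Omega$, then $\xi_x\cdot\nu(x)>0$.
\item[(G2)] Whenever $v=(1,\theta)$ is null and $\eta\cdot v=0$, the vector $\xi$
is spacelike and there is a null vector $v'$ with $\xi\cdot v'=0$ and
$\nabla^2\Phi\bigl((v',v),(v',v)\bigr)<0$.
\end{enumerate}
Then $W$ is contained in a trap in $U$ over $J$.
\end{proposition}

\begin{proof}
Fix $z\in\overline W$ with $t\in J$. Take an open neighborhood
$B\subset U\cap(J'\times\Ob)$ of $z$ with diameter less than one. Put
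$W_0=W\cap B$, and let $W_{k+1}$ be the set of inner points of links in $B$ with
both ends in $W_k$. The tubes of Section~\ref{sec:waves} show that these sets
are open. They increase with $k$, since arbitrarily short links pass through
every point of $M$. Their union $H$ contains every link in $B$ whose ends lie
in $H$.

We claim that $z\in H$. Suppose instead that $z\in G\triangleq B\setminus H$.
We have $\Phi\ge c$ on $G\times F$. Since $z\in\overline W$, there is a contact
pair $(z,\zeta)$, and it minimizes $\Phi$ on $G\times F$. Fix $\delta>0$ and take
$X,Y$ from \eqref{eq:sums}.

\step{Step 1. A null direction supplied by the core.}
Let $(-\eta_j,Y_j)\to(-\eta,Y)$ be jets of $F$ at points $\zeta_j\to\zeta$. The
function
\[
\psi_j(\zeta_j+w)=\eta_j\cdot w-\tfrac12Y_j(w,w)-|w|^2/j
\]
has a local maximum on $F$ at $\zeta_j$. For large $j$, (G1) gives
$\partial_\nu\psi_j(\zeta_j)<0$ whenever $\zeta_j\in\partial M$. There must be a
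null vector $v_j=(1,\theta_j)$ with $\eta_j\cdot v_j=0$ and
$\nabla^2\psi_j(v_j,v_j)\le0$. Otherwise $e^{N\psi_j}$ would be admissible at
$\zeta_j$ for large $N$. A subsequence gives a null vector
$v_\delta=(1,\theta_\delta)$ with
\[
\eta\cdot v_\delta=0,\qquad Y(v_\delta,v_\delta)\ge0.
\]
In particular, $\xi$ is spacelike by (G2).

\step{Step 2. The point $z$ is not on the boundary.}
Suppose that $z\in\partial M$. Write $\xi_x=\xi_\tau+\xi_\nu\nu$ with $\xi_\tau$
tangential. Then $\xi_\nu>0$ by (G1). Put
\[
\vartheta=-\xi_0\,\xi_\tau/|\xi_x|^2,\qquad\alpha=\sqrt{1-|\vartheta|^2}.
\]
Since $|\xi_0|<|\xi_x|$, we have $\alpha\ge\xi_\nu/|\xi_x|$ and
\[
|\xi_0+\xi_x\cdot\vartheta|=|\xi_0|\,\xi_\nu^2/|\xi_x|^2<\alpha\xi_\nu.
\]
Thus $\Phi(\cdot,\zeta)$ has negative derivative at $z$ along both
$(1,\vartheta-\alpha\nu)$ and $(-1,-\vartheta-\alpha\nu)$. Short segments in these
two directions form a link reflected at $z$, with both ends in $W_0$. This
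contradicts $z\notin H$.

\step{Step 3. The interior contradiction.}
Let $(\xi_j,X_j)\to(\xi,X)$ be jets of $G$ at points $z_j\to z$. If $v'$ is null
and $\xi_j\cdot v'=0$, then $X_j(v',v')\ge0$. Indeed, otherwise both points
$z_j\pm\eps v'$ would lie in $H$ for small $\eps>0$, and so would $z_j$.

Since $\xi$ is spacelike, each null $v'$ with $\xi\cdot v'=0$ is a limit of null
vectors annihilated by $\xi_j$. Hence $X(v',v')\ge0$ for all such $v'$. By
\eqref{eq:sums} and Step~1, the form $A+\delta A^2$ is nonnegative on every
$(v',v_\delta)$. Letting $\delta\to0$ along a subsequence on which $v_\delta$
converges contradicts (G2). This proves the claim.

\step{Step 4. Assemble the trap.}
Choose $k\ge1$ with $z\in W_k$, and an open neighborhood $O_k\Subset W_k$ of $z$.
Given $O_l\Subset W_l$ with $l\ge1$, cover $\overline{O_l}$ by finitely many
tubes in $B$ whose ends lie in $W_{l-1}$. This gives an open set
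$O_{l-1}\Subset W_{l-1}$ such that each point of $\overline{O_l}$ is an inner
point of a link in $B$ with ends in $O_{l-1}$. Continue down to $O_0\subset W$.

Select points $z$, finitely many in each unit time slab, whose neighborhoods
$O_k$ cover $\overline W\cap(J\times\Ob)$. The corresponding sets $O_l$ form a
locally finite family. Their union with $W$ is the required trap.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The convexity alternative}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) After scaling $d$ and adding a constant, we have $\nabla^2d>2I$ and $d>0$ on
$K$. Then $d(x)-(t-T/2)^2$ is a weight for large $T$, so $T_*(K)<\infty$. If
$T>T_*(K)$, some smaller time has a weight, and
Proposition~\ref{prop:positive} applies.

\smallskip
(ii) Take the core $F=\R\times F_0$ from Lemma~\ref{lem:core}(i). Set
$J=[0,\infty)$, $J'=(-1,\infty)$ and $U=\R\times(\Ob\setminus\overline\omega)$.
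Choose $a>1$ such that
\begin{equation}\label{eq:sphere}
(x-y)\cdot\nu(y)\le(a-1)|x-y|^2\qquad(y\in\partial\Omega,\ x\in\Ob).
\end{equation}
We apply Proposition~\ref{prop:thick} to
\[
\Phi(z,\zeta)=|x-y|\exp\bigl(Nt-a\rho(x)-a\rho(y)\bigr),
\]
choosing first $N$ large and then $c>0$ small. On $\{\Phi\le c,\ t\ge-1\}$ the
vector $e=x-y$ is uniformly small, so $\overline W\subset U$. At contact pairs
$e\ne0$.

Conditions (G1) and (G2) are unchanged if $\Phi$ is replaced by $\log\Phi$. For
this function,
\[
\xi=\Bigl(N,\frac e{|e|^2}-a\nabla\rho(x)\Bigr),\qquad
\eta=\Bigl(0,\frac e{|e|^2}+a\nabla\rho(y)\Bigr).
\]
Since $\nabla\rho=-\nu$ on $\partial\Omega$, inequality \eqref{eq:sphere} gives
(G1). The vector $\xi$ is spacelike when $|e|$ is small.

Let $v=(1,\theta)$ be null with $\eta\cdot v=0$, and put
$v'=(|\theta+\beta e|,\theta+\beta e)$. Then
\[
\xi\cdot v'=N|\theta+\beta e|+\beta-a\nabla\rho(y)\cdot\theta
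-a\nabla\rho(x)\cdot(\theta+\beta e).
\]
For $N\ge8a\|\nabla\rho\|_\infty$ and small $|e|$, this expression changes sign
on $[-2N,-N/2]$. Let $\beta$ be a zero in that interval. Along the line with
direction $(v',v)$, the vector $x-y$ is multiplied by an affine function with
value one and slope $\beta$. The second derivative of $\log\Phi$ along this line
is therefore
\[
-\beta^2-a\nabla^2\rho(x)(\theta+\beta e,\theta+\beta e)
-a\nabla^2\rho(y)(\theta,\theta)
\le-\frac{N^2}4+3a\|\nabla^2\rho\|_\infty<0.
\]
This proves (G2). The resulting trap contains $J'\times F_0$, so it contains a
point of $\{0\}\times\Omega$. Theorem~\ref{thm:trap} gives the invisible wave.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
Assume (a), and let $\omega'$ be an open neighborhood of $\overline\omega$.
Theorem~\ref{thm:main}(i), with $K=\Ob\setminus\omega'$, gives (b). An invisible
wave violates \eqref{eq:obs}, so (b) implies (c). If a compact set
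$K\subset\Ob\setminus\overline\omega$ fails \eqref{eq:CC}, apply
Theorem~\ref{thm:main}(ii) to an enlargement whose closure misses $K$. Thus (c)
implies (a).
\end{proof}

\subsection{The optimal time}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Choose $T_1$ with $T<T_1<T_*(K)$. Take the core $F$ over $I=J'=(0,T_1)$ from
Lemma~\ref{lem:core}(ii). Let $J$ be the closed interval of length $T$ centered
at $T_1/2$, and put $U=\R\times(\Ob\setminus\overline\omega)$. Fix $r>0$ such that
$2r$ is smaller than $r_1$, $(T_1-T)/2$ and $\dist(K,\overline\omega)$.

Let $\chi\ge0$ be smooth, zero on $(-\infty,-r/4]$ and positive on $[0,\infty)$.
Fix $N>4/r$ and set
\[
\gamma(t,\tau)=e^{Nt}\chi(\tau)+e^{-Nt}\chi(-\tau).
\]
Its derivatives in the first variable satisfy $\gamma_{tt}=N^2\gamma>0$ and
$|\gamma_t|\le N\gamma$. For $|\tau|\ge r/4$, the derivative $\gamma_t$ is
nonzero and has the sign of $\tau$. With $\eps>0$ small, take
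\[
\Phi(z,\zeta)=\tfrac12|z-\zeta|^2-\eps\gamma(t,t-s),\qquad c=r^2/2.
\]
Then $\overline W\subset U$. At a contact pair we have $|z-\zeta|=r+O(\eps)$, so
$s\in I$. Moreover,
\[
\xi_x=\eta_x=e\triangleq x-y,\qquad\eta_0=t-s+O(\eps),\qquad
\xi_0=\eta_0-\eps\gamma_t.
\]

\step{Step 1. Verify (G2).}
Suppose that $\eta_0+e\cdot\theta=0$ with $|\theta|=1$. Then $|\eta_0|\le|e|$,
and hence $|e|\ge r/2$. If $|t-s|\le r/4$, then $|\xi_0|<|e|$ for small $\eps$.
Otherwise $\eta_0$ and $\gamma_t$ have the same sign, so
$|\xi_0|<|\eta_0|\le|e|$. Thus $\xi$ is spacelike.

Choose a unit vector $\theta'$ with $\xi_0+e\cdot\theta'=0$, lying with $\theta$
in a closed half-plane bounded by $\R e$. Let $\alpha,\alpha'\in[0,\pi]$ be the
angles that $\theta,\theta'$ make with $e$. Then
\[
|\theta'-\theta|^2=4\sin^2\frac{\alpha'-\alpha}2
\le2|\cos\alpha'-\cos\alpha|=\frac{2\eps|\gamma_t|}{|e|}
\le\frac{4\eps N\gamma}r.
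\]
For $v=(1,\theta)$ and $v'=(1,\theta')$, the difference $t-s$ is constant along
$(v',v)$. Consequently,
\[
\nabla^2\Phi\bigl((v',v),(v',v)\bigr)=|\theta'-\theta|^2-\eps N^2\gamma<0.
\]

\step{Step 2. Arrange (G1).}
Convexity near $K$ gives (G1) with weak inequalities. Replacing $\Phi$ by
$\Phi-\eps'(\rho(x)+\rho(y))$ makes them strict. For small $\eps'>0$ this
preserves (G2). Indeed, the triples $(z,\zeta,v)$ range over a compact set, and
the hypothesis of (G2) is closed. Its conclusion is open, because a null vector
annihilated by a spacelike $\xi$ can be continued to nearby $\xi$.

Proposition~\ref{prop:thick} now gives a trap in $U$ over $J$. It contains
$F\cap\{t=T_1/2\}$, which is nonempty. Apply Theorem~\ref{thm:trap} and translate
$J$ to $[0,T]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:radius}]
We show that $T_*(K)=2R$, where $R=R(K)$. Place the center of the smallest ball
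containing $K$ at the origin. If $T>2R$, then
$|x|^2+\delta-(1-\delta)(t-T/2)^2$ is a weight for small $\delta>0$.

By minimality of the ball, the origin is a convex combination $\sum\lambda_ix_i$
of points $x_i\in K$ with $|x_i|=R$. Suppose that $T\le2R$ and that $\varphi$ is
a weight. The null segments from $z_0=(T/2,0)$ to
$z_i^\pm=z_0+\frac T2(\pm1,x_i/R)$ lie in $[0,T]\times K$. Since $\varphi$ is
convex along them,
\[
0>\varphi(z_i^\pm)\ge\varphi(z_0)+\nabla\varphi(z_0)\cdot(z_i^\pm-z_0).
\]
Averaging with the coefficients $\lambda_i/2$ gives $\varphi(z_0)<0$, a
contradiction.

The first assertion now follows from Theorem~\ref{thm:main}(i). For the second,
apply Theorem~\ref{thm:time} to a slightly smaller homothetic copy of $K$
contained in the interior of $K$.
\end{proof}

\subsection{Periodic counterexamples}

\begin{proof}[Proof of Theorem~\ref{thm:gcc}]
We construct traps independent of time and use Theorem~\ref{thm:trap} with
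$J=\TT=\R/2\pi\Z$.

For (ii), enclose the closures of the convex pieces in the interiors of disjoint
compact strictly convex bodies $D_i\subset\Omega$. Then
$\TT\times(\Ob\setminus\bigcup D_i)$ is a trap in
$\TT\times(\Ob\setminus\overline\omega)$. At a point over $\partial D_i$, one uses
a short segment of a supporting line. It remains to prove (i).

\step{Step 1. A graph containing no long ray.}
Let $0<\delta<\eps/5$ be small. Choose a finite set $Y\subset\Omega$, at distance
at least $\delta/2$ from $\partial\Omega$, such that every point of $\Ob$ is
within $\delta$ of $Y$. By a small perturbation, we arrange that no three points
of $Y$ are collinear, and that those within $7\delta$ of $\partial\Omega$ have
distinct nearest boundary points.

Join two points of $Y$ whenever their distance is at most $4\delta$. These edges
lie in $\Omega$, since $\rho$ differs from an affine function along them by
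$O(\delta^2)$. Also join each point of $Y$ within $2\delta$ of $\partial\Omega$
to its nearest boundary point. Call the resulting graph $\mathcal G$.

No two of these segments that meet are collinear. A generalized ray contained in
$\mathcal G$ therefore follows a single edge, or follows a normal segment with at
most one reflection. Its length is at most $4\delta$. Any sequence of generalized
rays of fixed length has a subsequence converging uniformly to a generalized ray
\cite[Proposition~24.3.12]{H}. Hence a sufficiently thin closed neighborhood $K$
of $\mathcal G$ in $\Ob$ contains no ray of length $5\delta$. We may also require
$|K|<\eps$.

\step{Step 2. Small balls at the vertices form a trap.}
Let $O=\TT\times\bigcup_{y\in Y}B(y,r)$, with $r$ small. We must find a link with
ends in $O$ through each point over $x=y+re$, where $y\in Y$ and $|e|=1$.

Suppose first that $\dist(y+2\delta e,\Ob)\le\delta/2$. Some $y'\in Y$ is then
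within $3\delta/2$ of $y+2\delta e$. Thus $[y,y']$ is an edge, and
$(y'-y)\cdot e\ge\delta/2$. The line from $y'$ through $x$ enters $B(y,r)$
immediately after $x$, which gives the link.

Otherwise $\rho(y+2\delta e)<-\delta/2$. It follows that $\rho(y)<2\delta$ and
$\nabla\rho(y)\cdot e<-1/4$. For small $r$, the inward normal line from $x$
therefore enters $B(y,r)$ immediately. Start from a point of the ball on that
line, pass through $x$ to the boundary, and return to the starting point. This
short normal reflection is the link.

All these links project within $O(r)$ of $\mathcal G$. Thus $O$ is a trap in the
cylinder over the relative interior of $K$, and the wave of
Theorem~\ref{thm:trap} vanishes over $\Omega\setminus K$.
\end{proof}

\end{document}
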